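\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{font=\normalfont,label=(\roman*)}

\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand*{\cstar}{\texorpdfstring{$C^*$\nobreakdash-\hspace{0pt}}{C*-}}
\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\A}{\mathcal A}
\newcommand*{\G}{\mathcal G}
\newcommand*{\CC}{\mathcal C}
\newcommand*{\Sub}{\mathcal S}
\newcommand*{\K}{\mathcal K}
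\newcommand*{\U}{\mathcal U}
\renewcommand*{\L}{\mathcal L}
\newcommand*{\sbe}{\subseteq}
\newcommand*{\redalg}[1]{C^*_{\mathrm{red}}(#1)}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A simple nuclear \cstar{}algebra without a \cstar{}diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simple, separable, unital and nuclear \cstar{}algebra that has no \cstar{}diagonal, and hence is not the \cstar{}algebra of any twisted principal \'etale groupoid. It is approximately homogeneous, so it is stably finite and satisfies the UCT. In fact, none of its abelian subalgebras has the extension property for pure states. Nor does it come from a closed Fell bundle over an inverse semigroup whose unit fiber is infinite-dimensional and of type~I and whose canonical expectation preserves all traces.

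The obstruction is a Borsuk--Ulam principle for products of finite $2$-groups, which we derive from Carlsson's solution of the Segal conjecture. It singles out one piece of the zero set of an equivariant map, and this rules out continuous fields of diffuse abelian subalgebras in the tracial representations of the algebra.
\end{abstract}

\maketitle

\section{Introduction}
Many of the \emph{nuclear} \cstar{}algebras that occur in practice are assembled from two ingredients, namely a well understood subalgebra and an amenable family of partial symmetries of it. \emph{Fell bundles over inverse semigroups}~\cite{Exel} are a very general language for such constructions. Buss and Mart\'inez~\cite{BM} introduced an \emph{approximation property} for these bundles, and proved that a bundle with this property and nuclear unit fiber has a nuclear cross-sectional \cstar{}algebra. One would like to know how much of the class of nuclear \cstar{}algebras is reached in this way if the unit fiber is commutative, or of type~I, and the symmetries act freely. For von Neumann algebras nothing is missed: every injective factor with separable predual comes from an amenable measured equivalence relation, and does so in essentially one way~\cite{CFW}.

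The topological counterpart of such a presentation is a \emph{\cstar{}diagonal}. Kumjian~\cite{Kumjian} introduced this notion and showed that the separable \cstar{}algebras with a diagonal are those of twisted \emph{principal} \'etale groupoids. Renault's \emph{Cartan subalgebras}~\cite{Renault} correspond to the larger class of topologically principal groupoids. In both cases the algebra is nuclear exactly when the groupoid is amenable~\cite{Takeishi}, so the whole difficulty lies in the existence of the subalgebra.

For \emph{simple} nuclear algebras the evidence has been positive. Li~\cite{Li} found a Cartan subalgebra in every classifiable \cstar{}algebra, and a diagonal in every stably finite one. Beyond classification, Li and Raad~\cite{LiRaad} constructed diagonals in a class of approximately homogeneous (AH) algebras that includes Villadsen's algebras of the first type. Keuppens and Mart\'inez~\cite{KM} recently gave a groupoid model for R\o rdam's simple algebra with a finite and an infinite projection. In the other direction, a separable nuclear algebra with a Cartan subalgebra satisfies the UCT~\cite{BarlakLi}, but no nuclear algebra is known to fail the UCT. Li and Renault~\cite{LiRenault} exhibited homogeneous algebras over spheres with no Cartan subalgebra. Their obstruction does not pass to simple inductive limits, since a subalgebra of the limit need not be compatible with any building block. To our knowledge, the following gives the first simple separable nuclear \cstar{}algebra without a diagonal.

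\begin{thmintro}[cf.\ Proposition~\ref{prop:algebra} and Theorem~\ref{thm:no-diagonal}]\label{thmintro:main}
There is a simple, separable, unital AH algebra $A$ in which no abelian subalgebra has the extension property for pure states. In particular, $A$ is nuclear, stably finite and satisfies the UCT, but it has no \cstar{}diagonal.
\end{thmintro}

Theorem~\ref{thmintro:main} comes from a restriction on all subalgebras of $A$, commutative or not. We call a conditional expectation \emph{tracial} if it preserves every tracial state.

\begin{thmintro}[cf.\ Theorem~\ref{thm:atoms} and Corollary~\ref{cor:fell}]\label{thmintro:fell}
If $B\sbe A$ is the range of a tracial conditional expectation, then there is a $\mathrm{II}_1$ factor representation $\pi$ of $A$ such that $\pi(B)''$ has a factor as a direct summand. Consequently, if $A\cong\redalg{\A}$ for a closed Fell bundle $\A$ over an inverse semigroup with type~I unit fiber and tracial canonical expectation, then the unit fiber is finite-dimensional.
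\end{thmintro}

The algebra $A$ is built from flat vector bundles whose structure groups are powers of the binary tetrahedral group. A tracial expectation onto $B$ makes the algebras $\pi(B)''$ depend continuously on $\pi$. Our Borsuk--Ulam principle (see Theorem~\ref{thm:heavy}) then provides a set of representations on which these algebras are governed by finite-dimensional ones that are invariant under a quaternion group. It also shows that one piece of this set is preserved by the elements of order three. Those elements permute the three Pauli matrices, and no abelian algebra can contain two of them.

Several ingredients have precedents. Point evaluations were used to obtain simplicity by Goodearl~\cite{Goodearl}, and topological obstructions were carried through simple inductive limits by Villadsen~\cite{Villadsen1,Villadsen2}. The idea of letting dimensions grow so fast that an obstruction becomes visible to traces is one that we recall from recent work of Toms on uniform property~$\Gamma$, although no result of that kind is used here. Bartsch~\cite{Bartsch} derived Borsuk--Ulam theorems for $p$-groups from the Segal conjecture. What we add on the topological side is the distinguished piece of the zero set, together with the fact that the factors of the product can be chosen one at a time.

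We do not decide whether $A$ has a Cartan subalgebra that is not a diagonal. We do show that such a subalgebra would have infinite-dimensional spectrum, and that its groupoid would have non-trivial isotropy on a set of positive measure for some invariant measure (see Corollary~\ref{cor:groupoids}).

The text is arranged as follows. Section~\ref{sec:pre} collects background on diagonals and on equivariant cohomotopy. Section~\ref{sec:bu} is purely topological and contains the Borsuk--Ulam principle. We build $A$ in Section~\ref{sec:construction}, and study equivariant families of subalgebras in Section~\ref{sec:families}. Theorems~\ref{thmintro:main} and~\ref{thmintro:fell} are proved in Section~\ref{sec:main}.

\textbf{Conventions:} subalgebras of a unital \cstar{}algebra are closed, self-adjoint and contain its unit, unless another unit is specified. Groupoids are second countable, locally compact, Hausdorff and \'etale. Maps between topological spaces are continuous, and representations of finite groups are finite-dimensional. We write $\L(H)$ for the operators on a Hilbert space $H$, and $V^P$ for the set of $P$-fixed points of $V$.

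\section{Preliminaries}\label{sec:pre}
We need a few facts on diagonals and traces (see Section~\ref{subsec:diagonals}), and one deep theorem from homotopy theory (see Section~\ref{subsec:cohomotopy}).

\subsection{Diagonals, groupoids and Fell bundles}\label{subsec:diagonals}
The terminology below follows~\cite{Kumjian,Renault}.

\begin{definition}
Let $B$ be a subalgebra of a unital \cstar{}algebra $A$.
\begin{enumerate}
\item An element $n\in A$ is a \emph{normalizer} of $B$ if $nBn^*\cup n^*Bn\sbe B$. We say $B$ is \emph{regular} if its normalizers generate $A$.
\item $B$ has the \emph{extension property} if each of its pure states extends to a unique state of $A$.
\item $B$ is a \emph{Cartan subalgebra} if it is maximal abelian, regular, and the range of a faithful conditional expectation. A \emph{\cstar{}diagonal} is a Cartan subalgebra with the extension property.
\item A conditional expectation $E\colon A\to B$ is \emph{tracial} if $\sigma\circ E=\sigma$ for every tracial state $\sigma$ of $A$.
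\end{enumerate}
\end{definition}

If $\A=(A_s)_{s\in S}$ is a Fell bundle over a unital inverse semigroup, then every $A_s$ consists of normalizers of $A_1$. Hence the unit fiber is regular in $\redalg{\A}$. The bundle is \emph{closed} if its canonical expectation takes values in $A_1$, rather than only in the bidual of $A_1$ (see~\cite{BM}). Twisted groupoids give closed bundles with commutative unit fiber. The next lemma, which is well known, says that freeness makes the expectation tracial.

\begin{lemma}\label{lemma:tracial}
Let $A$ be a unital \cstar{}algebra.
\begin{enumerate}
\item An abelian subalgebra with the extension property is the range of a tracial expectation.
\item Suppose that $A=\redalg{\G,\Sigma}$ for a twisted groupoid, and that the set of units with non-trivial isotropy is null for every invariant probability measure on $\G^0$. Then the canonical expectation onto $C(\G^0)$ is tracial.
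\end{enumerate}
\end{lemma}
\begin{proof}
If $D$ is as in (i), then $A=D\oplus\overline{\spn}[D,A]$ and the projection onto $D$ is a conditional expectation~\cite[Corollary~2.7]{ABG}. Traces vanish on its kernel.

For (ii), let $\sigma$ be a tracial state. Its restriction to $C(\G^0)$ is an invariant measure. It suffices to show that $\sigma(f)=0$ whenever $f$ is compactly supported in an open bisection disjoint from $\G^0$. The compact set $\{s(g): g\in\supp f,\ r(g)=s(g)\}$ is null. So we can choose $0\le h\le 1$ in $C(\G^0)$, equal to $1$ near this set, with $\sigma(h)$ as small as we wish. We have $|\sigma(fh)|\le\|f\|\sigma(h)$. Moreover, no arrow in the support of $f(1-h)$ has equal range and source. Thus $k_if(1-h)k_i=0$ for a sufficiently fine partition of unity $\sum_ik_i^2=1$, and it follows that $\sigma(f(1-h))=0$.
\end{proof}

\subsection{Equivariant stable cohomotopy}\label{subsec:cohomotopy}
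Our reference for this subsection is~\cite{May}. Let $P$ be a finite group, $Y$ a finite $P$-CW complex and $U$ an orthogonal representation of $P$. Write $S^U=U\cup\{\infty\}$, with base point $\infty$, and put
\[ \pi_P^U(Y)\coloneqq\varinjlim_V\,[Y_+\wedge S^V,S^{U\oplus V}]^P,\qquad h_P^U(Y)\coloneqq\pi_P^U(Y)\otimes\Z/2, \]
where $V$ runs over the orthogonal representations of $P$. The group $\pi_P^U(Y)$ is a module over the Burnside ring of $P$. We shall use the following structure, all of which is functorial for isomorphisms of triples $(P,Y,U)$.
\begin{itemize}
\item The smash product gives a biadditive product $h_P^U(Y)\times h_P^{U'}(Y)\to h_P^{U\oplus U'}(Y)$, compatible with pull-backs.
\item The constant map $Y\to\{0\}\sbe S^U$ defines the \emph{Euler class} $a_U\in h_P^U(Y)$.
\item If a normal subgroup $N\sbe P$ acts trivially on $Y$, then restricting representatives to $N$-fixed points gives a map $\Phi^N\colon h_P^U(Y)\to h_{P/N}^{U^N}(Y)$. It is additive and multiplicative, and it sends $a_U$ to $a_{U^N}$.
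\end{itemize}

The following is the Segal conjecture. It was proved by Carlsson~\cite{Carlsson}, and we use the pro-group form due to Adams, Haeberly, Jackowski and May~\cite{AHJM} (see also~\cite[Chapter~XX]{May}).

\begin{theorem}\label{thm:segal}
Let $P$, $Y$ and $U$ be as above, and let $I$ be the augmentation ideal of the Burnside ring of $P$. Let $J^0\sbe J^1\sbe\cdots$ be finite $P$-CW complexes, each a subcomplex of the next, whose union is contractible as a space. Then the projections $Y\times J^d\to Y$ induce an isomorphism of pro-groups
\[ \big\{\pi_P^U(Y)/I^r\pi_P^U(Y)\big\}_r\longrightarrow\big\{\pi_P^U(Y\times J^d)/I^r\pi_P^U(Y\times J^d)\big\}_{d,r}. \]
\end{theorem}

\begin{corollary}\label{cor:segal}
Suppose, in addition, that $P$ is a $2$-group.
\begin{enumerate}
\item The map $h_P^U(Y)\to h_P^U(Y\times J^{d'})$ is injective for all large $d'$.
\item Given $d'$, for all large $d$ the image of $h_P^U(Y\times J^d)$ in $h_P^U(Y\times J^{d'})$ equals the image of $h_P^U(Y)$.
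\end{enumerate}
\end{corollary}
\begin{proof}
The Burnside ring of a $2$-group is, modulo $2$, a finite local ring, so $I$ is nilpotent modulo $2$. Tensoring the isomorphism of Theorem~\ref{thm:segal} with $\Z/2$ therefore shows that the constant system $h_P^U(Y)$ is pro-isomorphic to $\{h_P^U(Y\times J^d)\}_d$. The two assertions spell this out.
\end{proof}

\section{A Borsuk--Ulam principle for products of \texorpdfstring{$2$}{2}-groups}\label{sec:bu}
In this section we fix finite groups $G_1,G_2,\dots$ with normal $2$-subgroups $P_j\sbe G_j$, and write $G_{[j]}\coloneqq G_1\times\dots\times G_j$. For each $j$ we also fix an orthogonal representation $U_j$ of $G_{[j]}$ such that $U_j^{P_j}=0$. We view $U_j$ as a representation of $G_{[\ell]}$ for all $\ell\ge j$. The symbols $P_{[j]}$, $X_{[j]}$ and $U_{[j]}$ denote the corresponding products and direct sums, which are trivial for $j=0$. Note that
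\begin{equation}\label{eq:fixed-U}
(U_{[j]})^{P_j}=U_{[j-1]}.
\end{equation}

\subsection{A degree modulo two}
The point of the following statement is that a single sequence of spaces works for all $\ell$.

\begin{proposition}\label{prop:degree}
There are non-empty finite free $G_j$-CW complexes $X_j$ and, for every $\ell\ge0$, additive maps
\[ \delta_\ell\colon h_{P_{[\ell]}}^{U_{[\ell]}}(X_{[\ell]})\to\Z/2\quad\text{and}\quad\delta_\ell'\colon h_{P_{[\ell]}}^{U_{[\ell]}\oplus U_{[\ell]}}(X_{[\ell]})\to\Z/2 \]
such that:
\begin{enumerate}
\item $\delta_\ell(a_{U_{[\ell]}})=1$;
\item $\delta_\ell'(ab)=\delta_\ell(a)\delta_\ell(b)$ for all $a,b$ in the domain of $\delta_\ell$;
\item $\delta_\ell$ is invariant under $G_{[\ell]}$, which acts by automorphisms of the triple $(P_{[\ell]},X_{[\ell]},U_{[\ell]})$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\ell=0$ both groups are $\Z/2$, and we take the identity maps. Suppose that the construction has been carried out up to $\ell-1$. Put $Y=X_{[\ell-1]}$, $P=P_{[\ell]}$ and $U=U_{[\ell]}$. Let $J^d$ be the join of $d+1$ copies of $G_\ell$. This is a finite free $G_\ell$-complex, and $\bigcup_dJ^d$ is contractible. Choose $d'\le d$ so that both assertions of Corollary~\ref{cor:segal} hold for $U$ and for $U\oplus U$, and let $X_\ell\coloneqq J^d$.

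For $V\in\{U,U\oplus U\}$ and $a\in h_P^V(Y\times X_\ell)$, there is a unique $\rho(a)\in h_P^V(Y)$ with the same image as $a$ in $h_P^V(Y\times J^{d'})$. Uniqueness shows that $\rho$ is additive, that it preserves Euler classes, and that $\rho(ab)=\rho(a)\rho(b)$ for $a,b$ of degree $U$. It also shows that $\rho$ commutes with $G_{[\ell]}$, because $Y\times J^{d'}$ is $G_{[\ell]}$-invariant. Since $P_\ell$ acts trivially on $Y$, by \eqref{eq:fixed-U} we may define
\[ \delta_\ell\coloneqq\delta_{\ell-1}\circ\Phi^{P_\ell}\circ\rho\quad\text{and}\quad\delta'_\ell\coloneqq\delta'_{\ell-1}\circ\Phi^{P_\ell}\circ\rho. \]
Properties (i)--(iii) follow from those of $\delta_{\ell-1}$, $\delta'_{\ell-1}$, $\Phi^{P_\ell}$ and $\rho$.
\end{proof}

\subsection{Generic values on zero sets}
Let $X_j$ be as in Proposition~\ref{prop:degree}, and fix $\ell$. By a \emph{zero set} we mean a set of the form $f^{-1}(0)$, where $f\colon X_{[\ell]}\to U_{[\ell]}$ is $P_{[\ell]}$-equivariant.

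\begin{theorem}\label{thm:heavy}
There is a collection of closed subsets of $X_{[\ell]}$, called \emph{heavy} sets, with the following properties.
\begin{enumerate}
\item If a zero set is partitioned into finitely many closed $P_{[\ell]}$-invariant subsets, then one of these is heavy.
\item Any two heavy sets intersect. In particular, heavy sets and zero sets are non-empty.
\item If $K$ is heavy and $g\in G_{[\ell]}$, then $gK$ is heavy.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $P=P_{[\ell]}$ and $U=U_{[\ell]}$. Let $Z=f^{-1}(0)$ be a zero set, and let $K\sbe Z$ be $P$-invariant and clopen in $Z$. Choose a $P$-invariant function $\lambda\colon X_{[\ell]}\to[0,1]$ that equals $1$ on $K$ and whose support misses $Z\setminus K$. Consider $f/\lambda\colon X_{[\ell]}\to S^U$, with value $\infty$ wherever $\lambda$ vanishes. This map is continuous, since at each zero of $\lambda$ either $f\ne0$ or $\lambda$ vanishes on a neighborhood. The admissible functions $\lambda$ form a convex set, so the class $e(f,K)\in h_P^U(X_{[\ell]})$ of $f/\lambda$ does not depend on $\lambda$. We declare $K$ heavy if $\delta_\ell(e(f,K))=1$ for some such $f$.

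Taking $\lambda=1$ and shrinking $f$ to $0$ gives $e(f,Z)=a_U$. If $K=K_1\sqcup K_2$, choose $\lambda_1$ and $\lambda_2$ with disjoint supports. Then $f/(\lambda_1+\lambda_2)$ factors through the fold map $S^U\vee S^U\to S^U$, and so $e(f,K)=e(f,K_1)+e(f,K_2)$. Since $\delta_\ell(a_U)=1$, we get (i).

Now let $(f,K)$ and $(f',K')$ be two such pairs with $K\cap K'=\emptyset$. We may again choose $\lambda$ and $\lambda'$ with disjoint supports. Then $(f/\lambda)\wedge(f'/\lambda')$ is constantly equal to the base point, whence
\[ \delta_\ell(e(f,K))\,\delta_\ell(e(f',K'))=\delta'_\ell\big(e(f,K)e(f',K')\big)=0. \]
This proves (ii). Finally, $gfg^{-1}$ is $P$-equivariant because $P$ is normal, and $e(gfg^{-1},gK)=g\cdot e(f,K)$. So (iii) follows from the invariance of $\delta_\ell$.
\end{proof}

Let $\phi$ be a locally constant $P_{[\ell]}$-invariant function on a zero set, with values in any set. It takes finitely many values, and by (i) and (ii) exactly one of its level sets is heavy.

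\begin{definition}
The \emph{generic value} $\gamma(\phi)$ is the value of $\phi$ on its heavy level set.
\end{definition}

\begin{corollary}\label{cor:generic}
Let $\phi_1,\dots,\phi_k$ be locally constant $P_{[\ell]}$-invariant functions on zero sets $Z_1,\dots,Z_k$.
\begin{enumerate}
\item Every zero set $Z\sbe Z_1\cap\dots\cap Z_k$ contains a point $x$ such that $\phi_i(x)=\gamma(\phi_i)$ for all $i$.
\item Suppose that $g\in G_{[\ell]}$ preserves $Z_1$, and that $\phi_1(gx)=\theta(\phi_1(x))$ for some function $\theta$ and all $x\in Z_1$. Then $\theta(\gamma(\phi_1))=\gamma(\phi_1)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The heavy level set of $(\phi_1,\dots,\phi_k)|_Z$ meets the heavy level set of each $\phi_i$, so all of its points satisfy (i). For (ii), let $K$ be the heavy level set of $\phi_1$, and evaluate $\phi_1$ at a point of $K\cap gK$.
\end{proof}

\section{Construction of the algebra}\label{sec:construction}
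We first build an increasing sequence of matrix algebras with group actions inside a $\mathrm{II}_1$ factor. We then twist them over the spaces provided by Section~\ref{sec:bu}.

\subsection{The matrix algebras}\label{subsec:matrices}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and let $Q=\{\pm1,\pm i\sigma_1,\pm i\sigma_2,\pm i\sigma_3\}$ be the quaternion group. The \emph{binary tetrahedral group} $T\sbe SU(2)$ is generated by $Q$ and $\frac12(1+i\sigma_1+i\sigma_2+i\sigma_3)$. It is finite and contains $Q$ as a normal subgroup. Conjugation by the last generator permutes $\sigma_1,\sigma_2,\sigma_3$ cyclically.

Given positive integers $r_1,r_2,\dots$, to be specified in a moment, put
\[ G_j\coloneqq T^{r_j},\qquad P_j\coloneqq Q^{r_j},\qquad W_j\coloneqq(\C^2)^{\otimes r_j},\qquad n_j\coloneqq2^{r_j}. \]
The \emph{words} in $\{1,\sigma_1,\sigma_2,\sigma_3\}^{\otimes r_j}$ form a basis of $\L(W_j)$ consisting of self-adjoint unitaries. They are eigenvectors for conjugation by $P_j$, with pairwise different characters, and $G_j$ permutes them up to sign. In particular, $P_j$ acts irreducibly on $W_j$.

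Define unitary representations $H_j$ of $G_{[j]}$ by
\[ H_0\coloneqq\C\quad\text{and}\quad H_j\coloneqq(H_{j-1}\otimes W_j)\oplus H_{j-1}^\circ, \]
where $H_{j-1}^\circ$ is a copy of $H_{j-1}$ with the \emph{trivial} action. Let $F_j\coloneqq\L(H_j)$, and let $e_j$ be its unit. The group $G\coloneqq\prod_jG_j$ acts on $F_j$ by conjugation, through $G_{[j]}$. We identify $F_{j-1}$ with a non-unital subalgebra of $F_j$ via the equivariant map $b\mapsto(b\otimes1)\oplus0$. We also put $\kappa_j(b)\coloneqq0\oplus b$ for $b\in F_{j-1}$. The range of $\kappa_j$ is fixed pointwise by $G$, and Schur's lemma gives
\begin{equation}\label{eq:fixed-F}
F_j^{P_j}=F_{j-1}\oplus\kappa_j(F_{j-1}).
\end{equation}

Give $F_j$ the norm $|\cdot|_j$ and the inner product that come from its normalized trace, and give the space $\End(F_j)$ of linear maps on $F_j$ the Hilbert--Schmidt inner product. Let $\Sub_j$ be the set of subalgebras of $F_j$ with unit $e_j$. We identify $C\in\Sub_j$ with the orthogonal projection $E_C\in\End(F_j)$ onto it. Then $\Sub_j$ is a finite union of orbits of the unitary group of $F_j$, and hence a compact submanifold of $\End(F_j)$.

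For $\eta\ge0$, let $\K_j(\eta)$ be the set of completely positive contractions $\Psi\in\End(F_j)$ that are self-adjoint for the inner product of $F_j$ and satisfy
\[ |\Psi(e_j)-e_j|_j\le\eta\quad\text{and}\quad|\Psi^2(b)-\Psi(b)|_j\le\eta\|b\|\quad\text{for all }b\in F_j. \]

\begin{lemma}\label{lemma:retraction}
There are $0<\eta_j\le2^{-j}$ and a continuous map $\K_j(\eta_j)\to\Sub_j$, written $\Psi\mapsto C(\Psi)$, which is equivariant for the unitary group of $F_j$ and satisfies $\|\Psi(b)-E_{C(\Psi)}(b)\|\le2^{-j}\|b\|$ for all $b\in F_j$.
\end{lemma}
\begin{proof}
An element of $\K_j(0)$ is a unital, trace-preserving, completely positive idempotent. By the Schwarz inequality and faithfulness of the trace, its range lies in its multiplicative domain, so it is a subalgebra. Thus the compact sets $\K_j(\eta)$ decrease to $\Sub_j$ as $\eta\to0$, and they eventually lie in any given tubular neighborhood of $\Sub_j$. Let $C(\Psi)$ be the point of $\Sub_j$ nearest to $\Psi$.
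\end{proof}

The number $\eta_j$ depends only on $r_1,\dots,r_j$. We may therefore choose the $r_i$ recursively so that $1/n_i\le2^{-i}(\eta_j/4)^2$ whenever $0\le j<i$. Then $c_j\coloneqq\prod_{i>j}n_i/(n_i+1)$ satisfies
\begin{equation}\label{eq:small}
(1-c_j)^{1/2}\le\eta_j/4,\qquad\text{and in particular}\quad c_j\ge c_0\ge15/16.
\end{equation}

Since $\dim H_j=(n_j+1)\dim H_{j-1}$, the AF algebra $\overline{\bigcup_jF_j}$ has a unique tracial state $\tau$, and $\tau(e_j)=c_j$. Its weak closure $R$ in the GNS representation is a $\mathrm{II}_1$ factor, in which $e_j$ increases to $1$. The group $G$ acts on $R$ by automorphisms. We write $\|b\|_2\coloneqq\tau(b^*b)^{1/2}$, and we let $p_j\colon R\to F_j$ be the orthogonal projection for this norm. It is the compression by $e_j$ followed by the trace-preserving expectation of $e_jRe_j$ onto $F_j$. Hence $p_j$ is a $G$-equivariant completely positive contraction with $p_j(1)=e_j$. Moreover, $\|p_j(b)-b\|_2\to0$ for every $b\in R$.

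\subsection{The inductive limit}
Consider the following representations of $G_{[j]}$, viewed as real ones:
\[ U_j'\coloneqq\End(F_j)\ominus\End(F_j)^{P_j},\qquad U_j''\coloneqq F_j\ominus F_j^{P_j},\qquad U_j\coloneqq U_j'\oplus(U_j'')^{\oplus j}. \]
They have no non-zero $P_j$-fixed vectors. From now on, $X_1,X_2,\dots$ are the spaces given by Proposition~\ref{prop:degree} for these data, and $X\coloneqq\prod_jX_j$. Choose points $y_j\in X_{[j]}$ so that, for each $m$, the projections of the points $y_j$ with $j\ge m$ are dense in $X_{[m]}$.

\begin{definition}\label{def:algebra}
Let $A^{(j)}$ be the \cstar{}algebra of $G_{[j]}$-equivariant maps $X_{[j]}\to F_j$. Define unital embeddings $\varphi_j\colon A^{(j-1)}\to A^{(j)}$ by
\[ \varphi_j(a)(x_1,\dots,x_j)\coloneqq a(x_1,\dots,x_{j-1})+\kappa_j\big(a(y_{j-1})\big). \]
For the rest of the paper, $A$ denotes the inductive limit of this system.
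\end{definition}

\begin{proposition}\label{prop:algebra}
The algebra $A$ is a simple, separable, unital AH algebra. There are unital embeddings $\pi_x\colon A\to R$, for $x\in X$, such that:
\begin{enumerate}
\item $x\mapsto\pi_x(a)$ is norm-continuous for every $a\in A$;
\item $\pi_{gx}=g\circ\pi_x$ for every $g\in G$;
\item $\pi_x(A)''=R$.
\end{enumerate}
\end{proposition}
\begin{proof}
The action on $X_{[j]}$ is free, so $A^{(j)}$ is the endomorphism algebra of the vector bundle $(X_{[j]}\times H_j)/G_{[j]}$ over a finite complex. Hence $A$ is a separable unital AH algebra. Let $0\ne a\in A^{(m)}$, and let $a^{(j)}$ be its image in $A^{(j)}$ for $j\ge m$. There is $j\ge m$ such that $a$ does not vanish at the projection of $y_j$. Then $a^{(j)}(y_j)\ne0$, so $a^{(j+1)}$ vanishes nowhere and generates $A^{(j+1)}$ as an ideal. It follows that $A$ is simple.

For $a\in A^{(m)}$, put
\begin{equation}\label{eq:pi}
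\pi_x(a)\coloneqq a(x_1,\dots,x_m)+\sum_{j>m}\kappa_j\big(a^{(j-1)}(y_{j-1})\big).
\end{equation}
The terms lie in the mutually orthogonal corners of $R$ given by $e_m$ and by the $e_j-e_{j-1}$, so the sum converges strongly. These formulas are compatible with the maps $\varphi_j$. They define a unital $*$-homomorphism on $A$, which is injective by simplicity. The series in \eqref{eq:pi} does not depend on $x$ and is fixed by $G$, which gives (i) and (ii).

Every $b\in F_m$ is the value at $(x_1,\dots,x_m)$ of some $a\in A^{(m)}$ with $\|a\|=\|b\|$. For such $a$ we have $\|\pi_x(a)-b\|_2\le\|b\|(1-c_m)^{1/2}$. Since $F_k\sbe F_m$ for $k\le m$ and $c_m\to1$, the algebra $\pi_x(A)$ is $\|\cdot\|_2$-dense in $R$. This proves (iii).
\end{proof}

\section{Equivariant families of subalgebras}\label{sec:families}
This section contains the obstruction. We treat families of subalgebras of $F_j$ first (see Proposition~\ref{prop:descent}), and then reduce families of subalgebras of $R$ to that case (see Theorem~\ref{thm:families}).

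\subsection{Families of finite-dimensional subalgebras}
For a finite-dimensional commutative $*$-subalgebra $C$ of $R$, with any unit, let $\alpha(C)$ be the largest value of $\tau$ on a minimal projection of $C$. Let $\CC_j\sbe\Sub_j$ be the set of commutative members of $\Sub_j$. The function $\alpha$ is conjugation invariant and locally constant on $\CC_j$.

Fix $j\ge1$, and let $C\in\CC_j^{P_j}$, that is, let $C\in\CC_j$ be globally $P_j$-invariant. We extract from $C$ some members of $\CC_{j-1}$. Put
\[ B\coloneqq\{e_{j-1}c:c\in C,\ ce_{j-1}=e_{j-1}c\}\sbe e_{j-1}F_je_{j-1}=F_{j-1}\otimes\L(W_j). \]
This is a $P_j$-invariant commutative algebra with unit $e_{j-1}$. It therefore decomposes as $B=\bigoplus_wB_w\otimes w$, where $w$ runs over the words and the $B_w$ are self-adjoint subspaces of $F_{j-1}$. Note that $B_1\in\CC_{j-1}$.

If $\alpha(B_1)>1/2$, let $q$ be the unique minimal projection of $B_1$ with $\tau(q)>1/2$, and put
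\[ L(C)\coloneqq\{w\ne1:qB_w\ne0\}. \]
Otherwise put $L(C)\coloneqq\emptyset$. For $w\in L(C)$, the space $qB_w$ is self-adjoint, and the product of any two of its elements lies in $qB_1=\C q$. Hence $qB_w=\C u_w$ for a self-adjoint element $u_w$ with $u_w^2=q$. We define $C^w\in\CC_{j-1}$ by
\[ C^w\coloneqq\spn\{e_{j-1},q,u_w\}\ \text{ if }w\in L(C),\qquad C^w\coloneqq\C e_{j-1}\ \text{ otherwise}. \]

\begin{lemma}\label{lemma:step}
With this notation, the following assertions hold.
\begin{enumerate}
\item If $L(C)=\emptyset$ and $\alpha(B_1)>1/2$, then $\alpha(C)\ge\alpha(B_1)$.
\item If $L(C)$ contains anticommuting words $w$ and $w'$, then $\alpha(C^w)\le1/2$.
\item The maps $C\mapsto B_1$ and $C\mapsto C^w$ from $\CC_j^{P_j}$ to $\CC_{j-1}$ are continuous and $G_{[j-1]}$-equivariant. The map $L$ is locally constant and $G_{[j-1]}$-invariant.
\item $L(gC)=gL(C)$ for $g\in G_j$, where $G_j$ permutes the words ignoring signs.
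\end{enumerate}
\end{lemma}
\begin{proof}
For (i), we first show that $\alpha(B)\le\alpha(C)$. The element $(-1,1,\dots,1)\in P_j$ acts on $F_j$ as conjugation by $s\coloneqq2e_{j-1}-e_j$, so this conjugation permutes the minimal projections $p$ of $C$. A minimal projection of $B$ is thus of the form $e_{j-1}p$ with $sps=p$, or of the form $e_{j-1}(p+sps)$ with $p\perp sps$. In the first case its trace is at most $\tau(p)$. In the second case $psp=0$, so $\tau(e_{j-1}p)=\tau(p)/2$, and its trace is exactly $\tau(p)$. Now, under the hypotheses of (i) we have $qB=\C q$, and hence $\alpha(C)\ge\alpha(B)\ge\tau(q)=\alpha(B_1)$.

For (ii), the elements $u_w\otimes w$ and $u_{w'}\otimes w'$ of $B$ commute. So $u_w$ and $u_{w'}$ anticommute, and $\tau(u_w)=0$. The minimal projections of $C^w$ are among $(q\pm u_w)/2$ and $e_{j-1}-q$, and all of these have trace at most $1/2$.

For (iii), let $\U$ be the unitary group of $F_j^{P_j}$. By \eqref{eq:fixed-F} it acts on both $\CC_j^{P_j}$ and $\CC_{j-1}$. By construction, $C\mapsto B_1$ and $C\mapsto C^w$ are $\U$-equivariant, and $L$ is $\U$-invariant. The group $G_{[j-1]}$ acts through $\U$, and an equivariant map is continuous on each orbit of the compact group $\U$. It thus suffices to see that these orbits are open in $\CC_j^{P_j}$. The latter is a submanifold of $\CC_j$, whose tangent space at $C$ is $(T_C\CC_j)^{P_j}$. The orbit map induces a $P_j$-equivariant surjection from the skew-adjoint part of $F_j$ onto $T_C\CC_j$. By averaging, it maps the Lie algebra of $\U$ onto $(T_C\CC_j)^{P_j}$. So the orbits are indeed open.

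Assertion (iv) holds because $g$ fixes $F_{j-1}$ pointwise and permutes the words up to sign.
\end{proof}

Fix $\ell$, and for $0\le j\le\ell$ put $\Gamma_j\coloneqq G_1\times\dots\times G_j\times P_{j+1}\times\dots\times P_\ell$. A \emph{$j$-set} is the zero set of a $\Gamma_j$-equivariant map $X_{[\ell]}\to U_{j+1}\oplus\dots\oplus U_\ell$. Since $P_{[\ell]}\sbe\Gamma_j$, it is a zero set in the sense of Section~\ref{sec:bu}.

\begin{proposition}\label{prop:descent}
Let $Z$ be a $j$-set, and let $Z\to\CC_j$, $x\mapsto C_x$, be continuous and $\Gamma_j$-equivariant. Then the generic value of $x\mapsto\alpha(C_x)$ is at least $c_0$.
\end{proposition}
\begin{proof}
We use induction on $j$. For $j=0$ we have $C_x=\C e_0$, and so $\alpha(C_x)=c_0$.

Let $j\ge1$. The component of $E_{C_x}$ in $U_j'$ defines a $\Gamma_j$-equivariant map $Z\to U_j'$. By Tietze's theorem and averaging, it extends to a $\Gamma_j$-equivariant map on $X_{[\ell]}$. Therefore
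\[ Z'\coloneqq\{x\in Z:C_x\text{ is }P_j\text{-invariant}\} \]
is a $(j-1)$-set, and it is invariant under $G_j$. For $x\in Z'$, let $B_{1,x}$, $C_x^w$ and $L(C_x)$ be the objects associated with $C_x$ above. The groups $P_j,\dots,P_\ell$ fix $C_x$ and act trivially on $F_{j-1}$. Together with Lemma~\ref{lemma:step}~(iii), this shows that $x\mapsto B_{1,x}$ and $x\mapsto C_x^w$ are continuous and $\Gamma_{j-1}$-equivariant on $Z'$. Likewise, $x\mapsto L(C_x)$ is locally constant and $P_{[\ell]}$-invariant.

By Corollary~\ref{cor:generic}~(i), there is $x\in Z'$ at which $L(C_x)$, $\alpha(C_x)$, $\alpha(B_{1,x})$ and all the $\alpha(C_x^w)$ take their generic values. The induction hypothesis gives
\begin{equation}\label{eq:induction}
\alpha(B_{1,x})\ge c_0>1/2\quad\text{and}\quad\alpha(C_x^w)\ge c_0>1/2\quad\text{for all }w\ne1.
\end{equation}
Moreover, the set $L(C_x)$ is $G_j$-invariant, by Lemma~\ref{lemma:step}~(iv) and Corollary~\ref{cor:generic}~(ii).

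Suppose that $L(C_x)$ contains a word $w$. Choose a tensor position in which $w$ has a Pauli matrix, and let $g\in G_j$ permute the Pauli matrices cyclically in that position only. Then $gw\in L(C_x)$ anticommutes with $w$. By Lemma~\ref{lemma:step}~(ii), this contradicts \eqref{eq:induction}. Hence $L(C_x)=\emptyset$, and Lemma~\ref{lemma:step}~(i) yields $\alpha(C_x)\ge\alpha(B_{1,x})\ge c_0$.
\end{proof}

\subsection{Families of von Neumann subalgebras}
We now pass to the factor $R$.

\begin{definition}
Let $N_x\sbe R$, for $x\in X$, be unital von Neumann subalgebras, with trace-preserving conditional expectations $E_x\colon R\to N_x$. The family $(N_x)_{x\in X}$ is \emph{continuous} if $x\mapsto E_x(b)$ is $\|\cdot\|_2$-continuous for every $b\in R$. It is \emph{equivariant} if $N_{gx}=g(N_x)$ for all $g\in G$ and $x\in X$.
\end{definition}

\begin{theorem}\label{thm:families}
Let $(N_x)_{x\in X}$ be a continuous equivariant family. Then there is $x\in X$ such that the center of $N_x$ has a minimal projection of trace at least $c_0$.
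\end{theorem}
\begin{proof}
For $m\ge1$, let $Y_m$ be the closed $G$-invariant set of those $x\in X$ for which
\begin{equation}\label{eq:almost-invariant}
\|E_x(b)-p_mE_x(b)\|_2\le\tfrac12\eta_m\|b\|\quad\text{for all }b\in F_m.
\end{equation}
The map $\Psi_{x,m}\coloneqq p_mE_x|_{F_m}$ is a completely positive contraction, and it is self-adjoint for the inner product of $F_m$. It satisfies
\[ \Psi_{x,m}(e_m)-e_m=p_mE_x(e_m-1),\qquad\Psi_{x,m}(b)-\Psi_{x,m}^2(b)=p_mE_x\big(E_x(b)-p_mE_x(b)\big). \]
Since $|\cdot|_m\le2\|\cdot\|_2$ on $F_m$, it follows from \eqref{eq:small} and \eqref{eq:almost-invariant} that $\Psi_{x,m}\in\K_m(\eta_m)$ for $x\in Y_m$. Let $C_{x,m}\coloneqq C(\Psi_{x,m})$ be given by Lemma~\ref{lemma:retraction}, and let $D_{x,m}\in\CC_m$ be its center. Passing to the center is equivariant for the unitary group, and hence continuous on $\Sub_m$. Thus $x\mapsto D_{x,m}$ is continuous and $G$-equivariant on $Y_m$, and the set
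\[ Y_m'\coloneqq\{x\in Y_m:\alpha(D_{x,m})\ge c_0\} \]
is closed.

\emph{We claim that $Y_1'\cap\dots\cap Y_k'\ne\emptyset$ for every $k$.} The set of all $E_x(b)$, with $x\in X$ and $b$ in the unit ball of $F_k$, is $\|\cdot\|_2$-compact. So there is $\ell>k$ such that
\begin{equation}\label{eq:tail}
\|E_x(b)-p_\ell E_x(b)\|_2\le\tfrac14\eta_m\|b\|\quad\text{for all }x\in X,\ m\le k\text{ and }b\in F_m.
\end{equation}
Embed $X_{[\ell]}$ into $X$ by fixing all later coordinates. This embedding is $G_{[\ell]}$-equivariant. For $j\le\ell$, let $f_j(x)$ be the component in $U_j'$ of the operator $p_jE_xp_{j-1}|_{F_j}$. The map $f_j\colon X_{[\ell]}\to U_j'$ is continuous and $G_{[\ell]}$-equivariant. Since $P_j$ acts trivially on $F_{j-1}$, we have $f_j(x)=0$ if and only if $p_jE_x(F_{j-1})\sbe F_j^{P_j}$.

Let $Z_m$ be the $m$-set on which $f_{m+1},\dots,f_\ell$ vanish. Take $1\le m\le k$, $x\in Z_m$ and $b\in F_m$. By \eqref{eq:fixed-F}, for $m<j\le\ell$ the difference $p_jE_x(b)-p_{j-1}E_x(b)$ lies in $\kappa_j(F_{j-1})$ and has norm at most $\|b\|$. These differences lie in mutually orthogonal corners under $1-e_m$. Hence
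\[ \|p_\ell E_x(b)-p_mE_x(b)\|_2\le(1-c_m)^{1/2}\|b\|\le\tfrac14\eta_m\|b\|. \]
Together with \eqref{eq:tail}, this shows that $Z_m\sbe Y_m$. By Proposition~\ref{prop:descent}, the generic value of $x\mapsto\alpha(D_{x,m})$ on $Z_m$ is at least $c_0$. As $Z_1\sbe Z_m$ for all $m\le k$, Corollary~\ref{cor:generic}~(i) gives a point of $Z_1$ that belongs to $Y_1'\cap\dots\cap Y_k'$. This proves the claim.

By compactness there is $x\in\bigcap_mY_m'$. Write $C_m\coloneqq C_{x,m}$, and let $q_m$ be a minimal projection of its center with $\tau(q_m)\ge c_0$. Since $R$ has separable predual, the center of $N_x$ is generated by a self-adjoint contraction $z$. Put $z_m\coloneqq E_{C_m}(p_m(z))$. By Lemma~\ref{lemma:retraction},
\[ \|z_m-z\|_2\le2^{-m}+\|p_mE_xp_m(z)-z\|_2\le2^{-m}+2\|p_m(z)-z\|_2\longrightarrow0. \]
For a unitary $u$ of $C_m$, Lemma~\ref{lemma:retraction} and \eqref{eq:almost-invariant} give $\|u-E_x(u)\|_2\le2^{1-m}$. Since $E_x(u)$ commutes with $z$, we obtain
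\[ \|uz_m-z_mu\|_2\le2\|z_m-z\|_2+2^{2-m}. \]
Averaging $uz_mu^*$ over all such $u$, we get self-adjoint contractions $z_m'$ in the center of $C_m$ with $\|z_m'-z\|_2\to0$. We have $z_m'q_m=\lambda_mq_m$ for some $\lambda_m\in[-1,1]$. Along a subsequence, $\lambda_m\to\lambda$ and $\|(z-\lambda)q_m\|_2\to0$. For every $\varepsilon>0$, the spectral projection of $z$ for $(\lambda-\varepsilon,\lambda+\varepsilon)$ thus has trace at least $c_0$. So does the spectral projection for $\{\lambda\}$, and this one is minimal in the center of $N_x$.
\end{proof}

\section{Non-existence of \cstar{}diagonals}\label{sec:main}
It remains to apply Theorem~\ref{thm:families} to the algebra $A$ of Definition~\ref{def:algebra}. The first assertion of the next result is the first half of Theorem~\ref{thmintro:fell}.

\begin{theorem}\label{thm:atoms}
Let $B\sbe A$ be a subalgebra.
\begin{enumerate}
\item If $B$ is the range of a tracial expectation, then there is $x\in X$ such that $\pi_x(B)''$ has a factor summand whose unit has trace at least $15/16$.
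\item If $B$ is finitely generated, then there is $x\in X$ such that $\pi_x(B)''$ has a non-zero finite-dimensional summand.
\end{enumerate}
\end{theorem}
\begin{proof}
For (i), let $E\colon A\to B$ be tracial, and put $N_x\coloneqq\pi_x(B)''$. This family is equivariant by Proposition~\ref{prop:algebra}~(ii). Since $\tau\circ\pi_x$ is a tracial state, we have $\tau(\pi_x(b^*a))=\tau(\pi_x(b^*E(a)))$ for all $a\in A$ and $b\in B$. This means that
\[ E_x(\pi_x(a))=\pi_x(E(a))\quad\text{for all }a\in A. \]
Given $c\in R$, $x_0\in X$ and $\varepsilon>0$, choose $a\in A$ with $\|c-\pi_{x_0}(a)\|_2<\varepsilon$. For all $x$ near $x_0$,
\[ \|E_x(c)-\pi_x(E(a))\|_2\le\|c-\pi_x(a)\|_2<\varepsilon. \]
As $x\mapsto\pi_x(E(a))$ is continuous, so is the family $(N_x)_{x\in X}$. Now apply Theorem~\ref{thm:families} and \eqref{eq:small}.

For (ii), let $b_1,\dots,b_m$ generate $B$. For $j>m$, the components of $p_j\pi_x(b_1),\dots,p_j\pi_x(b_m)$ in $U_j''$ define an equivariant map $X\to(U_j'')^{\oplus m}\sbe U_j$. Finitely many of these maps have a common zero, by Theorem~\ref{thm:heavy} applied to a copy of $X_{[\ell]}$ in $X$. By compactness, all of them vanish at some $x$. Then \eqref{eq:fixed-F} shows that every $p_j\pi_x(b_i)$ with $j>m$ lies in $F_m+(1-e_m)R(1-e_m)$, and hence so does $\pi_x(b_i)$. Thus compression by $e_m$ is a non-zero normal $*$-homomorphism $\pi_x(B)''\to F_m$, which gives the desired summand.
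\end{proof}

We can now complete the proof of Theorem~\ref{thmintro:main}.

\begin{theorem}\label{thm:no-diagonal}
No abelian subalgebra of $A$ has the extension property. In particular, $A$ has no \cstar{}diagonal, and it is not isomorphic to $\redalg{\G,\Sigma}$ for any twisted principal groupoid $(\G,\Sigma)$.
\end{theorem}
\begin{proof}
Suppose that $D\sbe A$ is abelian and has the extension property. By Lemma~\ref{lemma:tracial}~(i) and Theorem~\ref{thm:atoms}~(i), some $\pi_x(D)''$ has a minimal projection $q$. There is a character $\chi$ of $D$ such that $\pi_x(d)q=\chi(d)q$ for all $d\in D$. For every normal state $\omega$ of $R$ with $\omega(q)=1$, the state $\omega\circ\pi_x$ extends $\chi$. All these states of $A$ therefore coincide. Since $\pi_x(A)''=R$, the algebra $qRq$ has only one normal state, which is impossible in a $\mathrm{II}_1$ factor. The last assertion follows because the functions on the unit space of a twisted principal groupoid form a \cstar{}diagonal~\cite{Kumjian}.
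\end{proof}

For Fell bundles, regularity takes over the role of the extension property.

\begin{lemma}\label{lemma:regular}
Let $B\sbe A$ be regular. If some $\pi_x(B)''$ has a minimal projection, then $B$ is finite-dimensional.
\end{lemma}
\begin{proof}
Identify $A$ with $\pi_x(A)$. Put $N\coloneqq B''$, and let $t>0$ be the trace of some minimal projection of $N$. The supremum $z$ of all minimal projections of $N$ with trace $t$ is central in $N$. The algebra $Nz$ is finite-dimensional, since $\tau(z)\le1$.

Let $n$ be a normalizer of $B$, and hence of $N$. Let $p\in N$ be a minimal projection of trace $t$ with $np\ne0$. As $pn^*np\in\C p$, a scalar multiple $v$ of $np$ satisfies $v^*v=p$. Moreover, $vv^*\in N$ and $v^*Nv\sbe pNp=\C p$. So $vv^*$ is a minimal projection of $N$ with trace $t$, and $znp=np$. It follows that $nz=znz$. The same holds for $n^*$, so $z$ commutes with $n$. By regularity $z$ is central in $R$, that is, $z=1$.
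\end{proof}

\begin{corollary}\label{cor:fell}
Suppose that $A\cong\redalg{\A}$ for a Fell bundle $\A=(A_s)_{s\in S}$ over a unital inverse semigroup. Then $A_1$ is finite-dimensional in each of the following cases:
\begin{enumerate}
\item $A_1$ is of type~I, the bundle is closed, and its canonical expectation is tracial;
\item $A_1$ is finitely generated.
\end{enumerate}
\end{corollary}
\begin{proof}
The subalgebra $A_1$ is regular and contains the unit of $A$. In both cases Theorem~\ref{thm:atoms} gives $x\in X$ such that $\pi_x(A_1)''$ has a type~I factor as a summand. Hence Lemma~\ref{lemma:regular} applies.
\end{proof}

This finishes the proof of Theorem~\ref{thmintro:fell}. For groupoids it takes the following form.

\begin{corollary}\label{cor:groupoids}
Suppose that $A\cong\redalg{\G,\Sigma}$ for a twisted groupoid with infinite unit space. Then $\G^0$ has infinite covering dimension, and some invariant probability measure gives positive mass to the set of units with non-trivial isotropy. This applies, in particular, to the groupoid of any Cartan subalgebra of $A$.
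\end{corollary}
\begin{proof}
A finite-dimensional compact metrizable space embeds in a Euclidean space, so its algebra of continuous functions is finitely generated. Both conclusions therefore follow from Corollary~\ref{cor:fell} and Lemma~\ref{lemma:tracial}~(ii). For the last sentence, note that $A$ has no one-dimensional corners, by Proposition~\ref{prop:algebra}~(iii). Hence its maximal abelian subalgebras are infinite-dimensional.
\end{proof}

\begin{remark}
Traciality is used only to make the family $(\pi_x(B)'')_{x\in X}$ continuous. In the presence of isotropy the expectation onto a Cartan subalgebra need not be tracial, and this is why Corollary~\ref{cor:groupoids} stops short of excluding all Cartan subalgebras. The proof also uses the finiteness of $R$, and we make no claim about the stabilization of $A$.
\end{remark}

The obstruction disappears as soon as the algebra is made classifiable, as our last example shows.

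\begin{example}
Let $\mathcal Z$ be the Jiang--Su algebra. The algebra $A\otimes\mathcal Z$ is simple, separable, unital, nuclear, stably finite and $\mathcal Z$-stable, and it satisfies the UCT. By~\cite{Li} it has a \cstar{}diagonal. On the other hand, the embedding $A\to A\otimes\mathcal Z$ induces isomorphisms of the $K$-groups and of the trace simplices. Thus, among simple nuclear \cstar{}algebras satisfying the UCT, the existence of a \cstar{}diagonal is not determined by the $K$-groups, the traces and their pairing.
\end{example}

\end{document}
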